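\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{otherthm}{Theorem}[section]
\newtheorem{lemma}[otherthm]{Lemma}
\newtheorem{proposition}[otherthm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[otherthm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[otherthm]{Remark}
\newtheorem{question}[otherthm]{Question}
\newtheorem{claim}[otherthm]{Claim}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Diff}{\mathit{Diff}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Eme}{\mathscr{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
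\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}

\begin{document}
\title{Robust High Emergence for Area-Preserving Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The metric emergence of a conservative dynamical system is the number of probability measures needed to describe its ergodic decomposition with precision $\epsilon$. Berger conjectured that this number typically grows super-polynomially, in suitable open sets of systems. We prove that among the smooth area-preserving surface diffeomorphisms with an elliptic periodic point, super-polynomial growth holds on an \emph{open} and dense set, and at all small scales. More precisely, we show that universal maps form an open set, and that each of them has super-polynomial emergence. The proof is based on the construction of piecewise polynomial maps which simulate themselves at a smaller scale while cancelling the effect of every small perturbation.
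\end{abstract}

\subjclass[2020]{37E30; 37A35, 37C20, 37E20, 37J40}
\keywords{Emergence, ergodic decomposition, universal dynamics, renormalization, KAM theorem.}

\maketitle
\tableofcontents

\section*{Introduction}

Suppose that we wish to tabulate the long-term statistics of an area-preserving map, with an average error of at most $\epsilon$. If the map is ergodic, a single entry is enough. If it is an integrable twist map, we need about $1/\epsilon$ entries, one for each thin band of invariant circles. Berger \cite{Be1} called \emph{emergence} the length of the shortest table, and asked whether there are typical systems for which no table of polynomial length will do.

Let $M$ be a compact Riemannian surface with a normalized smooth area form $\Leb$, and let $\Diff^\infty_\Leb(M)$ be the group of smooth diffeomorphisms that preserve this form. If $f$ is one of them, then the \emph{empirical measure}
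\[
\mathbf e^f(x):=\lim_{n\to\infty}\frac1n\sum_{i=0}^{n-1}\delta_{f^i(x)}
\]
exists for almost every $x$. Its law is the ergodic decomposition of $\Leb$. We compare probability measures by means of the Wasserstein distance $\mathsf W_1$.

\begin{definition}[Metric emergence \cite{Be1,BBo}]
The \emph{metric emergence} $\Eme_\Leb(f)(\epsilon)$ is the least number $k$ of probability measures $\mu_1,\dots,\mu_k$ such that
\[
\int_M\min_{i}\mathsf W_1(\mathbf e^f(x),\mu_i)\,d\Leb(x)\le\epsilon .
\]
It is \emph{high} if it is not bounded by any polynomial in $1/\epsilon$.
\end{definition}

Berger conjectured that, in many classes of differentiable dynamics, there are open sets in which high emergence is typical: see \cite[Conjecture~A]{Be1} and \cite[Conjecture~2.2]{Be3}. Berger and Bochi \cite{BBo} gave the first examples. They proved that for a Baire generic $f\in\Diff^\infty_\Leb(M)$ with an elliptic periodic point, the emergence is $\exp(\epsilon^{-2+o(1)})$ along a sequence of scales. Berger and Turaev extended this to symplectic maps that are typical in the sense of Kolmogorov, in any dimension (see \cite[\S2.3]{Be3}). There are also real-analytic examples \cite{Be2}, and dense sets of examples in dissipative Newhouse domains \cite{KNS,BBi}.

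In these works the complexity is put in by an infinite sequence of ever smaller perturbations, and nothing prevents one more perturbation from taking it out. The lower bound obtained on open sets in \cite{BBo} comes from KAM circles, and is of order $1/\epsilon$. So it remained possible that maps with polynomial emergence are dense, or have full probability for natural measures on the space of maps. Our main result rules this out.

\begin{theorem}\label{t:main}
In the set of maps $f\in\Diff^\infty_\Leb(M)$ that have an elliptic periodic point, there is an open and dense subset on which
\begin{equation}\tag{$>P$}\label{e.main}
\lim_{\epsilon\to0}\frac{\log\Eme_\Leb(f)(\epsilon)}{-\log\epsilon}=\infty .
\end{equation}
\end{theorem}

Since the conclusion holds for every map in an open set, the conjecture is true for conservative surface diffeomorphisms whatever meaning is given to the word ``typical''. In the language of \cite{BBo}, property \eqref{e.main} says that the ergodic decomposition has infinite lower quantization dimension.

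A map is \emph{weakly stable} if all nearby maps have only hyperbolic periodic points. Every other map is a limit of maps with an elliptic point. Hence:

\begin{maincor}
There is an open and dense subset of $\Diff^\infty_\Leb(M)$ whose elements either are weakly stable or satisfy \eqref{e.main}.
\end{maincor}

The open set has an intrinsic description. A \emph{renormalized iteration} of $f$ is a map $\Psi^{-1}\circ f^t\circ\Psi$ from the closed unit disk to $\R^2$, where $\Psi$ is an embedding into $M$, with constant Jacobian, of a possibly larger disk. Following Turaev \cite{Tu}, we call $f$ \emph{universal} if its renormalized iterations are $C^\infty$-dense among the area- and orientation-preserving embeddings of the unit disk into the plane. Gelfreich and Turaev \cite{GT}, building on \cite{GTS}, proved that a $C^\infty$-generic area-preserving map with an elliptic periodic point is universal (see also \cite[\S1]{BT}). Thus Theorem~\ref{t:main} follows from:

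\begin{theorem}\label{t:univ}
The set of universal maps is open in $\Diff^\infty_\Leb(M)$, even for the $C^{r_0}$ topology, where $r_0$ is a finite constant. Every universal map satisfies \eqref{e.main}.
\end{theorem}

\begin{remark}
The genericity theorem of \cite{GT} is also proved in the real-analytic category. So \eqref{e.main} holds as well on an open and dense set of analytic maps with an elliptic point, for the topology used there.
\end{remark}

\medskip

Let us describe the mechanism. Complexity that is written in the small details of a map can be erased by a small perturbation. To be robust, it has to be generated by the dynamics. We construct a piecewise polynomial map $Q$, which executes a program encoded in the digits of the initial condition. For a suitable program, the return map is again $Q$, at a smaller scale. To first order, a perturbation with Hamiltonian $H$ changes this return map by a sum $\sum_k H\circ h_k$, where the $h_k$ are the intermediate iterates. We design the program so that, up to a change of coordinates, this sum almost vanishes for \emph{every} $H$. Then $Q$ is an attracting fixed point of renormalization. Moreover, perturbations can be made to decay like an arbitrarily high power of the scale. This leaves room for super-polynomially many KAM islands with different statistics.

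Several ingredients come from elsewhere. Self-simulation as a protection against noise is due to G\'acs \cite{Ga}, for cellular automata. The encoding of a tape by baker's maps is that of Moore \cite{Moo}. Cancelling a systematic error by repeating an operation in different frames is the principle of dynamical decoupling in quantum control; see \cite{KV}. We also use Prouhet's partitions \cite{Wr}, and commutators of shears in the manner of Anders\'en and Lempert \cite{AL}. The idea of obtaining many separated statistics from the periodic orbits of a horseshoe appears in \cite{BBo}.

Our bound holds at all scales and on an open set, but it is weaker than the stretched exponential one which holds generically along a sequence of scales. The proof also makes essential use of the preservation of area.

\begin{question}
Is there an open set of diffeomorphisms with stretched exponential emergence?
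\end{question}

\subsection*{Organization of the paper}
In Section~\ref{s:machines} we define machines, and reduce attraction under renormalization to a linear estimate. In Section~\ref{s:program} we construct the programmable machine. Section~\ref{s:cancel} contains two procedures for cancelling errors. They are combined in Section~\ref{s:fixed} to prove that this machine is attracting. Theorem~\ref{t:univ} is proved in Section~\ref{s:emergence}.

\subsection*{Notation}
We use the maximum norm on $\R^2$ and $\CC^2$, and we put $J(x,y):=(-y,x)$. Rectangles are compact, with sides parallel to the axes. If $D$ is a rectangle, then $\kappa D$ is its image under the homothety of ratio $\kappa$ about its center, and $D_\CC$ is the closed polydisk with the same center and radii. Hamiltonians are always considered modulo constants.

\section{Machines and their renormalizations}\label{s:machines}

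\subsection{Machines}

A \emph{sheet} is a copy of $\R^2$, viewed inside a copy of $\CC^2$.

\begin{definition}
A \emph{machine} consists of finitely many sheets, finitely many disjoint rectangles in them, called \emph{pieces}, and, for each piece $D$, a real polynomial automorphism $g_D$ of Jacobian $1$ from the sheet of $D$ to some sheet. The sets $g_D(D)$ are required to be disjoint. A \emph{perturbation} of the machine is a family of smooth area-preserving embeddings $g_D\circ(\id+v_D)$ of its pieces.
\end{definition}

\begin{definition}\label{d:sim}
A machine $F$ \emph{simulates} a machine $G$ if there is a map $\psi$ with the following properties. It sends each sheet of $G$ onto a sheet of $F$ by a real affine isomorphism, and its Jacobian is the same on all sheets. Moreover, each piece $D$ of $G$ has an itinerary $D_0,\dots,D_{t-1}$ of pieces of $F$, with $t\ge1$, such that the maps $h_k:=g_{D_{k-1}}\circ\dots\circ g_{D_0}\circ\psi$ satisfy
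\[
h_k(D_\CC)\subset(\tfrac12D_k)_\CC\quad\text{for }0\le k<t,\qquad h_t=\psi\circ g_D .
\]
The \emph{cost} of the simulation is the maximum of the times $t$ and of the norms of the linear parts of $\psi^{\pm1}$.
\end{definition}

Simulations can be composed, and the cost is submultiplicative.

\begin{definition}
A map $f\in\Diff^\infty_\Leb(M)$ \emph{realizes} a perturbation $\tilde F$ of a machine if there are a map $\Psi$ from the union of the pieces to $M$ and integers $t_D\ge1$ such that:
\begin{itemize}
\item on the union of the pieces of each sheet, $\Psi$ is a smooth embedding with constant Jacobian;
\item $f^{t_D}(\Psi(z))=\Psi(\tilde F(z))$ whenever $z\in D$ and $\tilde F(z)$ lies in a piece.
\end{itemize}
The \emph{distortion} is the maximum of the times $t_D$ and of the Lipschitz constants of the inverses of these embeddings. We say that $f$ \emph{approximates} $F$ if it realizes a sequence of perturbations converging to $F$ in the $C^\infty$ topology.
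\end{definition}

If $F$ simulates $G$, then a small perturbation $\tilde F$ of $F$ \emph{induces} the perturbation $\tilde G:=\psi^{-1}\circ\tilde F^t\circ\psi$ of $G$. Its $C^r$ size is at most a constant times that of $\tilde F$. If $f$ realizes $\tilde F$, then it realizes $\tilde G$ through $\Psi\circ\psi$, and the distortion is multiplied by at most the cost.

\begin{definition}
A machine $Q$ is \emph{$N$-attracting} if there is $\Lambda>1$ such that, for every large enough $r$, there is $\delta>0$ with the following property. If $f$ realizes a perturbation of $Q$ of $C^r$ size less than $\delta$, then it realizes a sequence of perturbations $Q^{(k)}$ that converges to $Q$ in $C^\infty$, with distortion $O(\Lambda^k)$ and $C^r$ size $O(\Lambda^{-Nk})$.
\end{definition}

\subsection{A linear criterion for attraction}

A \emph{noise} on a machine $F$ is a family $H=(H_D)$ of functions that are continuous on the polydisks $D_\CC$, holomorphic inside, and real on $D$. We think of $H_D$ as the Hamiltonian of $v_D$. If $F$ simulates $G$, the \emph{error} on a piece $D$ of $G$ is
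\[
E_D(H):=\sum_{k=0}^{t-1}H_{D_k}\circ h_k .
\]
Divided by the Jacobian of $\psi$, it is the Hamiltonian of the induced perturbation, to first order.

A \emph{gauge} $\xi$ is a family of real polynomial vector fields, one on each sheet, with the same constant divergence. Its \emph{coboundary} $\partial\xi$ is the family of Hamiltonians of the divergence-free fields $g_D^*\xi-\xi$. It describes the effect of a change of coordinates.

We denote by $10Q$ the machine obtained from $Q$ by replacing each piece $D$ by $10D$, when the disjointness conditions still hold.

\begin{lemma}\label{l:criterion}
There is an absolute constant $C_0$ with the following property. Suppose that $Q$ simulates $10Q$ with cost at most $\Lambda$, and that the radii of the pieces of $Q$ lie in $[\Lambda^{-1},\Lambda]$. Suppose that there is a continuous linear map of finite rank $H\mapsto\xi(H)$, from noises to gauges, such that on each $(10D)_\CC$, modulo a constant,
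\[
|E_D(H)-\partial\xi(H)|\le\theta\sup|H|,\qquad\text{where }0<\theta':=C_0\Lambda^6\theta<1 .
\]
Then, for large $r$, every $f$ that realizes a sufficiently $C^r$-small perturbation of $Q$ realizes perturbations $Q^{(k)}\to Q$ in $C^\infty$, with distortion $O((2\Lambda)^k)$ and $C^r$ size $O(\theta'^k)$.
\end{lemma}

\begin{proof}
We use on each piece the affine coordinates in which it is $[-1,1]^2$. Write a perturbation as $v=v'+v''$, where $v'$ is the Taylor polynomial of degree less than $r$ at the center. Taking the maximum over the pieces, put
\[
\|v\|:=\sup_{D_\CC}|v'|+\max_{|\alpha|=r}\sup_D\frac{|\partial^\alpha v|}{\alpha!}.
\]
This norm is equivalent to the $C^r$ norm. Preservation of area gives $\operatorname{div}v=-\det Dv$. So $v'$ differs by $O(\|v\|^2)$ from the Hamiltonian field of a polynomial noise $H$.

Let $\phi$ be the time-one map of the multiple of $\xi(H)$ that compensates $\partial\xi(H)$. On bounded sets it is $\id+O(\|v\|)$ in every $C^{r'}$ norm, and it has the same constant Jacobian on all sheets. We conjugate the induced perturbation by $\phi$, restrict it to the pieces of $Q$, and call the result $\mathcal Rv$. If $f$ realizes $v$, then it realizes $\mathcal Rv$, and the distortion is multiplied by at most $2\Lambda$. By induction along the itinerary, we have in $C^r$:
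\[
\mathcal Rv=\sum_k(Dh_k)^{-1}\,v\circ\tilde h_k-(\text{coboundary term})+O(\|v\|^2),
\]
where the perturbed iterates $\tilde h_k$ equal $h_k+O(\|v\|)$ in $C^r$.

In the terms containing the polynomial $v'$, we can replace $\tilde h_k$ by $h_k$. By hypothesis and Cauchy's estimates, these terms together with the coboundary term have norm at most $\frac12\theta'\|v\|+O(\|v\|^2)$. Here a factor $\Lambda^2$ accounts for each of the two normalizations and for the Jacobian of $\psi$.

Now consider $v''$. By Taylor's formula, its Taylor coefficients of order at most $r$ at $z$ are bounded by those of the polynomial
\[
w\mapsto\|v\|\sum_{|\alpha|=r}(|z_1|+w_1)^{\alpha_1}(|z_2|+w_2)^{\alpha_2}.
\]
Since $|h_k|\le\frac12$ on $(10D)_\CC$, the absolute values of the Taylor coefficients of a component of $h_k$, at any point of $D$, add up to at most $\frac12(\frac98)^2<0.64$. For $\tilde h_k$, up to order $r$, the sum is less than $0.7$. For $v''\circ\tilde h_k$ it is therefore at most $(r+1)\,0.7^r\|v\|$. Multiplying by the polynomials $(Dh_k)^{-1}$ and summing over $k$ costs a factor independent of $r$. So if $r$ is large and $\|v\|$ is small, then $\|\mathcal Rv\|\le\theta'\|v\|$. We let $Q^{(k)}$ be given by $\mathcal R^kv$.

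Finally, let $r'>r$. Since $\|D\tilde h_k\|\le\frac12$, the chain rule bounds $\|D^{r'}\mathcal Rv\|$ by $C'2^{-r'}\sup\|D^{r'}v\|$ plus a locally bounded function of $\|v\|_{C^{r'-1}}$, where $C'$ depends on neither $r$ nor $r'$. We may assume that $C'2^{-r}<1$. By induction on $r'$, the sequence $(\mathcal R^kv)$ is bounded in every $C^{r'}$. By interpolation, it tends to zero in $C^\infty$.
\end{proof}

\section{A programmable machine}\label{s:program}

\subsection{Circuits}

Fix an integer $d\ge3$ and an even integer $m\ge2$. All objects now depend on a large integer $n$, and we put
\[
\lambda:=m^{2^n}.
\]
A \emph{layer} is one of the following maps on a finite set of sheets.
\begin{itemize}
\item A vertical or horizontal \emph{shear}, $(x,y+\kappa x^e)$ or $(x+\kappa y^e,y)$, on one sheet, and the identity on the others. Here $0\le e\le d$ and $\kappa\in\pm m^\Z$.
\item A \emph{permutation} of the sheets.
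\item A \emph{split} from a sheet $a$ to a sheet $b$, at a scale $\sigma\in m^\Z$. On $a$, it is defined on the two \emph{sides} $|x\mp\sigma|\le\sigma/10$. It moves the side near $\sigma$ to $b$, without changing coordinates, and fixes the other side. It is undefined on $b$, and is the identity on the other sheets.
\item A \emph{merge}, that is, the inverse of a split.
\end{itemize}
A \emph{circuit} is a finite sequence of layers, listed in the order of execution. Its \emph{degree} is the largest degree of the polynomial maps given by its initial segments. It \emph{runs within $(K,s)$} at a complex point if all the successive images of this point have norm at most $K$, and satisfy $|x\mp\sigma|\le\sigma\lambda^{-s}$ whenever they pass through a side of a split or merge.

A circuit is \emph{tame} if its numbers of sheets and layers are bounded by a polynomial in $n$, and all the numbers $|\kappa|$ and $\sigma$ lie in $[\lambda^{-C},\lambda^C]$. A machine is \emph{tame} if its maps are given on the polydisks $D_\CC$ by a tame circuit, possibly with extra sheets, along which all points have norm at most $\lambda^C$.

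The following convention is essential. \emph{Until the end of Section~\ref{s:fixed}, the letter $C$ denotes constants that depend only on $d$ and on the constants so denoted in the hypotheses. They never depend on $m$, nor on the integers $N$ and $R$ introduced later. Polynomial bounds in $n$ may depend on everything, and $n$ is taken large last.} In particular, every polynomially bounded quantity is less than $\lambda$.

The successive shears $(x,y+\kappa x)$, $(x-y/\kappa,y)$, $(x,y+\kappa x)$ give the map $(-y/\kappa,\kappa x)$. So $J$ is a product of three linear shears, and the \emph{zoom} $(\kappa x,y/\kappa)$ is a product of six. We put
\[
S_e:=(x,y+x^e),\qquad Z_l:=(m^{2^l}x,m^{-2^l}y)\quad(0\le l\le n).
\]
Let $Z$ be the zoom of ratio $z=m^{t}$. Then
\begin{equation}\label{e.zoom}
Z^{-1}\circ S_e^{\pm m^{t'}}\circ Z=(x,\;y\pm m^{t'+(e+1)t}x^e).
\end{equation}
If $|t|\le C2^n$, then $Z$ is a product of $O(n)$ maps $Z_l$, or of $O(n)$ maps $Z_l^{-1}$. Every vertical shear of a tame circuit has the form \eqref{e.zoom}, with $0\le t'\le e$.

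\begin{lemma}[Sorting]\label{l:sort}
There is an absolute constant $c\in(0,\frac1{100})$ such that the following holds.
\begin{enumerate}
\item Let $\Delta\in[\lambda^{-C},\lambda^C]$ be a power of $m$. Consider on a sheet the complex strips $|x-\Delta i|\le10c\Delta$, $|y|\le\lambda^C$, where the integer $i$ is polynomially bounded. For each $i_0$, there is a tame circuit that moves the strips with $i\ge i_0$ to a second, unoccupied sheet and fixes the others.
\item Let $s\le C$. On points of norm at most $\lambda^C$, a split or merge of a tame circuit can be replaced by a tame circuit, on the same sheets, that runs within $(\lambda^C,s)$.
\end{enumerate}
In both cases, all intermediate points have norm at most $\lambda^C$.
\end{lemma}

\begin{proof}
Let $\chi(X):=(3X-X^3)/2$. Given powers $\alpha_0,\alpha_1,\dots$ of $m$, we apply successively the maps
\[
(x_{t+1},y_{t+1})=(\alpha_{t+1}\chi(x_t/\alpha_t)-y_t,\;x_t),
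\]
each of which is a product of boundedly many layers. The numbers $X_t:=x_t/\alpha_t$ satisfy $X_{t+1}=\chi(X_t)-y_t/\alpha_{t+1}$. Given tolerances $\eta_t<1$, let $\alpha_{t+1}$ be the least power of $m$ above $2\alpha_t/\eta_t$, and for $t=0$ also above $\sup|y_0|/\eta_0$. As long as $|X_t|\le2$, the sequence $(X_t)$ is a pseudo-orbit of $\chi$ with jumps at most $\eta_t$. When $X_T$ is close enough to $\pm1$, we split at scale $\alpha_T$, and then undo the previous maps on both sheets.

For (b), take $\alpha_0=\sigma$. We have $|\chi(\pm1+\zeta)\mp1|\le2|\zeta|^2$ for $|\zeta|\le1$. Put $r_0=1/10$, $r_{t+1}=3r_t^2$ and $\eta_t=r_t^2$. Then $|X_t\mp1|\le r_t$. The first $T$ with $r_T\le\lambda^{-s}$ is $O(n)$, and $\prod_{t<T}2m/\eta_t\le\lambda^C$.

For (a), first translate by $-\Delta(i_0-\frac12)$. Take $\alpha_0=\alpha\Delta$, with $\alpha$ of polynomial size, so that $1/(4\alpha)\le|\operatorname{Re}X_0|\le1$. We have $|\operatorname{Im}X_0|\le40c|\operatorname{Re}X_0|$. The fixed point $0$ of $\chi$ has the real multiplier $3/2$, and $(0,1]$ lies in the basin of $1$. Linearizing $\chi$ at $0$, we see that if $c$ is small, then the orbit of $X_0$ stays near $[-1,1]$ and comes within $1/20$ of the sign of $\operatorname{Re}X_0$ after $T=O(\log\alpha)$ iterates. So tolerances $\alpha^{-O(1)}$ suffice, and $\alpha^{O(\log\alpha)}\le\lambda$.
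\end{proof}

By repeating (a), we can distribute the strips of a sheet over distinct sheets. By inverting it, we can gather them. The same holds for horizontal strips.

\subsection{The machine $Q_n$}

An \emph{instruction} is one of the following layers on four sheets: the identity, a shear with $\kappa=\pm1$, a linear shear with $\kappa=\pm m^{\pm2^l}$ and $0\le l\le n$, or a split or merge at scale $1$. We number the instructions from $1$ to $A=O(n)$. Let $B$ be the least power of $m$ such that $cB\ge2(A+1)$, and let $L:=\lfloor\log\lambda/\log B\rfloor$. Note that $L$ grows faster than every polynomial in $n$. Put
\begin{equation}\label{e.stack}
I:=[-cB,cB],\qquad p_b(t):=b+t/B,\qquad I_b:=p_b(I)=[b-c,b+c].
\end{equation}
For a word $w=w_1\dots w_k$, let $p_w:=p_{w_1}\circ\dots\circ p_{w_k}$. We think of $p_w(t)$ as a stack of letters on top of the number $t$.

The machine $Q_n$ has sheets $(\pm,\iota,a)$, where $\iota$ is an instruction and $1\le a\le4$. Its pieces and maps are the following, where $1\le b\le A$.
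\begin{itemize}
\item The piece $I\times I_b$ of $(+,\iota,a)$ goes to $(+,b,a)$ by $(p_\iota(x),p_b^{-1}(y))$.
\item The piece $I\times I_0$ of $(+,\iota,a)$ goes to $(-,\iota,a)$. If $\iota$ is a horizontal shear, we apply it to $(a,u)$, where $u=\lambda^4(B^Lx,y)$. Otherwise the coordinates are unchanged.
\item The piece $I_b\times I$ of $(-,\iota,a)$ goes to the same sheet by $(p_b^{-1}(x),p_b(y))$.
\item The piece $I_0\times I$ of $(-,\iota,a)$ goes to a sheet $(+,\iota,\cdot)$. Unless $\iota$ is a horizontal shear, we apply it to $(a,u)$, where $u=\lambda^4(x,B^Ly)$. Otherwise $a$ and the coordinates are unchanged. If $\iota$ is a split or merge involving $a$, this piece is replaced by those of its two subrectangles $|u_1\mp1|\le1/100$ on which $\iota$ is defined.
\end{itemize}
On each sheet, the pieces lie in parallel strips, and their images do too. Hence $10Q_n$ is a tame machine: we distribute the strips by Lemma~\ref{l:sort}, apply the required map to each, and gather the images.

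\begin{proposition}\label{p:program}
The machine $Q_n$ simulates every tame machine, with cost at most $\lambda^C$.
\end{proposition}

\begin{proof}
We rewrite the circuit of the machine as a list of instructions.

\step{First step: four sheets}
After a dilation, all points have norm at most $c$. We store the $i$-th sheet in sheet $1$, translated by $(i,0)$. Writing permutations as products of transpositions, we can assume that each layer involves at most two sheets. To execute it, we bring the corresponding strips to sheets $2$ and $3$ by Lemma~\ref{l:sort}(a), using sheet $4$ as temporary storage. Then we center them, perform the layer, and put them back. A transposition only requires translations. We obtain a tame circuit on four sheets, without permutations. By Lemma~\ref{l:sort}(b), we can assume that it runs within $(\lambda^C,1)$.

\step{Second step: instructions}
We dilate again, by a small factor $\eta$. A shear of degree $e\ge1$ then has the form \eqref{e.zoom}, or the symmetric one, with $z^{\pm1}\le\lambda^C\eta^{-(e-1)/(e+1)}$. So the zoomed points have norm at most $\lambda^C\eta^{2/(e+1)}$.

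The translation $(x,y+\kappa)$ is obtained by applying successively
\[
(x+1,y),\quad(x,y+\kappa x),\quad(x-1,y),\quad(x,y-\kappa x).
\]
We write these two linear shears as in \eqref{e.zoom}. Their zooms contract $x$, and the zoomed $y$ is at most $\lambda^C\eta^{1/2}$. A split or merge is conjugate to one at scale $1$ by a zoom that contracts $y$.

We can therefore choose $\eta=\lambda^{-C}$ so that all points have norm at most $2$ before and after each zoom. Expanding the zooms, we get a polynomially long list of instructions that runs within $(\lambda^3,1)$.

\step{Third step: execution}
Pad the list with identities to length $L+1$, and write it as $w_L,\dots,w_1,\iota$. Define
\[
\psi(a,u):=\big(\lambda^{-4}u_1,\;p_w(\lambda^{-4}u_2)\big)\quad\text{in the sheet }(+,\iota,a).
\]
The machine empties the second stack into the first, turns, brings the letters back, and turns again. This takes $2L+2$ steps. It executes $w_L$ on $(a,u)$, because vertical shears and splits commute with vertical translations, and symmetrically for horizontal shears. It also replaces $(\iota,w_1,\dots,w_L)$ by $(w_L,\iota,w_1,\dots,w_{L-1})$. After $L+1$ such rounds the whole list has been executed and the letters are back in place. Since each $p_b$ sends the disk of radius $cB/2$ into itself, the inclusions of Definition~\ref{d:sim} hold.
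\end{proof}

\subsection{Approximation of other machines}

\begin{lemma}\label{l:jets}
Let $X$ be a homogeneous Hamiltonian vector field of degree $k\ge2$. There is a product of shears of degree at most $2$, with real coefficients, that equals $\id+X+O(|u|^{k+1})$. The number of factors is bounded in terms of $k$ alone. The coefficients are rational if those of $X$ are.
\end{lemma}

\begin{proof}
Composition adds leading terms. Cubic Hamiltonians are spanned by the cubes of $x$, $y$ and $x\pm y$, whose flows are quadratic shears conjugated by linear ones. This gives the case $k=2$. A group commutator produces the Lie bracket of the leading terms. We conclude by induction, since every monomial of degree $k+2\ge4$ is a rational multiple of the Poisson bracket of $x^3$ or $y^3$ with a monomial of degree $k+1$.
\end{proof}

\begin{proposition}\label{p:approx}
Fix $d$, $m$ and a large $n_0$, and suppose that $f$ approximates $Q_{n_0}$. Then $f$ approximates every machine given by a circuit with arbitrary real coefficients, scales and degrees, provided that the complex pieces pass through the interiors of the sides of the splits and merges.
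\end{proposition}

\begin{proof}
The machine $Q_{n+1}$ is tame with respect to $n$. So $Q_n$ simulates $Q_{n+1}$ for all $n\ge n_0$, and $f$ approximates all these machines. A machine given by a fixed circuit with parameters $d$ and $m$ is tame, so $f$ approximates it too.

It remains to approximate general layers by such circuits, uniformly on compact sets. Splits are reduced to scale $1$ by zooms. Shears of degree at most $2$ are approximated since $\Z[1/m]$ is dense in $\R$. For $e>2$, Lemma~\ref{l:jets} gives a product of them equal to $(x,y+\kappa x^e)+O(|u|^{e+1})$. Its conjugates by $(tx,t^ey)$ are again such products, and converge to $(x,y+\kappa x^e)$ as $t\to0$.
\end{proof}

By Lemma~\ref{l:sort}(b), this applies to the machines $Q_n$ with any other parameters $d$ and $m$.

\section{Cancellation of errors}\label{s:cancel}

We first correct errors under the assumption that an operation has the same noise each time it is used, and that its inverse has the opposite noise. Then we show how to enforce this assumption.

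In this section a circuit may have an integer \emph{counter} $j$. It then acts on triples (sheet, $j$, $u$), and two more kinds of layers are allowed: a \emph{shift} $j\mapsto j\pm1$ on one sheet, and a permutation of the sheets depending on $j$. Counters always remain polynomially bounded. An orbit segment is \emph{balanced} if it starts and ends with $j=0$, and its shifts can be grouped in pairs $j\mapsto j+1$, $j+1\mapsto j$ that take place at the same point of the plane, as a function of the initial point.

\subsection{Coherent noise}

A \emph{gate} is either a single layer or a circuit made of shears. A \emph{word} is a sequence of letters $g^{\pm1}$, where $g$ ranges over a finite alphabet of gates. A \emph{coherent noise of degree $R$} assigns to each gate $g$ a polynomial $H_g(u)$ of degree less than $R$, which may depend on the sheet, the side and $j$. The \emph{error} of a word is a sum along the orbit: a letter $g$ contributes $H_g$ at the point where it is applied, and a letter $g^{-1}$ contributes $-H_g$ at the point which it reaches.

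\begin{proposition}\label{p:rigid}
Given $d$ and $R$, there is $m_0$ such that the following holds if $m_0$ divides $m$. In any tame circuit we can add four sheets and replace each layer by a word with the same effect, in gates of degree at most $d$, so that:
\begin{enumerate}
\item The new circuit is tame, and each word has degree at most $C$. Where a layer runs within $(K,s)$, with $K\le\lambda^C$, its word runs within $(\lambda^C,s)$.
\item For each coherent noise of degree $R$ there is a gauge, depending linearly on it, whose coboundary is the total error along every balanced orbit segment of the iterates of the original circuit.
\item The word of a permutation $\pi$ consists of letters $\pi$ and $\pi^{-1}$, which alternate, and of subwords between them. Each subword does not involve the counter, and acts as one and the same map of the plane on all the original sheets.
\end{enumerate}
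\end{proposition}

\begin{proof}
We add two auxiliary sheets $*$ and $**$, and two parking sheets. All sheets except $*$ and $**$ are called \emph{ordinary}. The alphabet contains the permutations and splits of ordinary sheets that we need, and the gates of the first step.

\step{First step: a common library}
The \emph{library} consists of the shift and of the maps
\begin{gather*}
T_1:=(x+1,y),\quad T_2:=(x,y+1),\quad S_1':=(x+y,y),\quad Y:=(2x,y/2),\\
S_1,\dots,S_d,\qquad Z_0,\dots,Z_n.
\end{gather*}
For $h$ in the library, let $h_*$ be the gate that acts as $h$ on the sheet $*$ and trivially elsewhere. For an ordinary sheet $a$, let $\tau_a$ and $\tau'_a$ be the transpositions of $a$ with $*$ and with $**$. Consider the word
\[
\tau_a,\ h_*,\ \tau_a^{-1},\ \tau'_a,\ h_*^{-1},\ \tau_a'^{-1}.
\]
On the other ordinary sheets it is the identity, with no error. On $a$ it acts as $h$, with error $\Phi_a-\Phi_a\circ h+H_h$. Here $\Phi_a$ is the noise of $\tau_a$ on $a$, and $H_h$ does not depend on $a$. The first two terms form a coboundary, which we subtract from all noises.

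So we can apply $h$ on any ordinary sheet, with a noise $H_h$ common to all of them. We replace the shifts by these words and their inverses. Their errors cancel in pairs along a balanced segment.

For each $j$ we will choose a field $\xi_j$ of constant divergence, the same on all sheets, and subtract its coboundary from the noises of the plane maps $h$. Along a balanced segment, these coboundaries add up to that of $\xi_0$. Call a word \emph{clean} if its error vanishes after this subtraction. We fix $j$, and look for clean words that depend neither on $j$ nor on the noise. All errors below have degree at most some $R_1$, which depends only on $R$ and $d$.

\step{Second step: operations on errors}
A \emph{loop} is a word whose effect is the identity. A linear operator on polynomials of degree at most $R_1$, modulo constants, is \emph{admissible} if it has coefficients in $\Z[1/m]$ and raises degrees by at most one.

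\begin{claim}\label{c:operators}
Let $\mathcal O$ be an admissible operator independent of $n$, and let $0\le l\le n$. If a loop has error $E$, then a product of boundedly many conjugates of this loop and its inverse has error $2^l\mathcal OE$. The conjugating words have length $O(n)$, degree at most $2$, and coefficients at most $\lambda$ in all their initial segments.
\end{claim}

\begin{proof}[Proof of the claim]
Conjugating a loop by $g$ replaces $E$ by $E\circ g$. The spaces of homogeneous polynomials are absolutely irreducible and pairwise non-isomorphic under $\mathrm{SL}(2,\Z)$. By Burnside's theorem, rational combinations of linear substitutions give all degree-preserving operators on polynomials of degree at most $2R_1$. Composition with $T_1$ has a nonzero component from degree $k$ to degree $k-1$ for $k\ge2$, and composition with $S_2$ has one from $k$ to $k+1$.

So there is an integer $m_1$, independent of $m$, with the following property. Take any operator that sends a monomial of degree $k$ to one of degree at most $k+1$, and kills the other monomials. Then $m_1$ times this operator is an integer combination of substitutions by words in $T_1,T_2,S_1,S_1'$ with at most one letter $S_2$. Factor the operator through the monomial $x^k$, and insert $Z_0^{-t}Y^{l'}$. This yields its multiple by $m_1^2m^{-kt}2^{kl'}$. The claim follows if $m_1$ divides $m$.
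\end{proof}

We will use finitely many rational operators, all independent of $m$ and $n$. We choose $m_0$ to be a multiple of $m_1$ and of their denominators.

To \emph{correct} a word is to precede it by a loop given by the claim. The corrected word and its inverse are then used in place of the old ones, and $H_g$ denotes the error of the current word for $g$. If $h$ and $ghg^{-1}$ have clean words, then
\begin{equation}\label{e.loop}
\text{the loop}\quad h,\ g,\ (ghg^{-1})^{-1},\ g^{-1}\quad\text{has error}\quad H_g\circ h-H_g .
\end{equation}

\step{Third step: cleaning the library}
The operator $\nabla H:=H\circ T_1-H$ is onto, so a choice of gauge makes $T_1$ clean. The kernel of $\nabla$ is spanned by $x$ and the powers of $y$. On the span of the other monomials, $\nabla$ followed by integration in $x$ is the identity plus an operator that lowers degrees. So $\nabla$ has an admissible left inverse there. By \eqref{e.loop}, we can correct $T_2$ so that its error has the form $\alpha x+\varphi(y)$. This is the coboundary of a gauge that commutes with $T_1$: a multiple of $y\partial_y$, plus the field of a Hamiltonian depending only on $y$. So we can make $T_2$ clean too.

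By Euler's identity and the same triangularity argument, the nonlinear part of $H$ is obtained by admissible operators from $H\circ T_1^2-H$ and $H\circ T_2^2-H$. Hence:
\begin{equation}\label{e.linear}
\text{if both $gT_i^2g^{-1}$ have clean words, we can make $H_g$ linear.}
\end{equation}
We apply this to $S_1$, $S_1'$ and $Y$. The word $(S_1S_1'^{-1}S_1)^2$ for $-\id$ then has a linear error. We remove it by adding a constant field to the gauge. This keeps the translations clean and the other three errors linear. Now \eqref{e.loop} with $h=-\id$ gives the error $-2H_g$, so we can make $S_1$, $S_1'$ and $Y$ clean.

Next we treat $S_2,\dots,S_d$ in turn. By \eqref{e.linear}, we can assume that $H_{S_e}=\alpha x+\beta y$. Since $S_e$ commutes with $S_1$, \eqref{e.loop} gives a loop with error $\beta x$, which lets us remove $\beta y$. The relation $S_e\circ Y=Y\circ S_e^{2^{e+1}}$ then gives a loop with error $(2-2^{e+1})\alpha x$, which lets us remove $\alpha x$.

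Finally, each $Z_l$ commutes with $Y$, and $H\mapsto H\circ Y-H$ multiplies $x^ay^b$ by $2^{a-b}-1$. So we can make the error of $Z_l$ a polynomial $\varphi_l$ in $xy$. Since $Z_0T_1Z_0^{-1}=T_1^m$, the left inverse of $\nabla$ lets us make $\varphi_0=0$. The relation $Z_{k+1}=Z_k^2$ gives a loop with error $\varphi_{k+1}-2\varphi_k$, and
\[
\varphi_l=\sum_{k<l}2^{l-k-1}(\varphi_{k+1}-2\varphi_k).
\]
One last correction, by Claim~\ref{c:operators}, makes all the $Z_l$ clean. By \eqref{e.zoom} and conjugation by $J$, every shear of the circuit has a clean word.

\step{Fourth step: permutations}
We can apply a clean word to all ordinary sheets, one after another. The resulting map commutes with any permutation $\pi$ of these sheets, even one depending on $j$. So we make the error of $\pi$ linear by \eqref{e.linear}, and then zero by using $h=-\id$. The word obtained has property (c).

\step{Fifth step: splits}
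Let $g$ be a split from $a$ to $b$, and let $a',b'$ be the parking sheets. With clean words for the permutations, consider
\[
g,\ (b\,b'),\ g^{-1},\ (a\,a')(b\,b'),\ g^{-1},\ (a\,b'),\ g,\ (a\,a')(b\,b').
\]
This word has the same effect as $g$. Let $H_\pm$ be the noises of $g$ on the two sides, and $H_o$ its noise on another sheet $o$. The errors on the two sides and on $o$ are respectively
\[
H_--H_--H_{a'}+H_{a'},\quad H_+-H_{b'}-H_++H_{b'},\quad H_o-H_o-H_o+H_o .
\]
So the word is clean. For a merge we use its inverse. This proves (b).

\step{Conclusion}
The corrections are nested to a depth that depends only on $d$, and each level multiplies lengths by a polynomial in $n$. Completed loops have no effect. So each initial segment of a word is a composition of at most $C$ maps of degree at most $d$ with coefficients at most $\lambda^C$. Splits are only used at the point where the original one was. This proves (a).
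\end{proof}

\subsection{Frames}

The next lemma produces a negative multiple of a Hamiltonian as a sum of its pull-backs.

\begin{lemma}\label{l:frames}
Given $N$ and $R'$, there is $p$ with the following property. For every integer $q$, there are products $F_1,\dots,F_p$ of rational shears of degree at most $2$ such that
\[
\sum_{k=1}^pH\circ F_k=-qH+\mathrm{const}+O(|u|^N)
\]
for every polynomial $H$ of degree at most $R'$. The number of nonlinear factors of each $F_k$ is bounded in terms of $N$ alone.
\end{lemma}

\begin{proof}
Start with the affine maps $u\mapsto z\pm Gu$, where $z\in\{0,\dots,R'\}^2$ and $G$ ranges over four elements of $\mathrm{SL}(2,\Z)$ that span all $2\times2$ matrices. Add an element of $\mathrm{SL}(2,\Z)$ with trace $-q$ and its inverse; their sum is $-q\cdot\id$. This defines $p$, and the identity holds in degree $1$.

Suppose that it holds in degrees less than $e$, where $2\le e<N$. Precompose a map $F_k$ whose affine part is $z+Gu$ with a map $\id+X+O(|u|^{e+1})$ from Lemma~\ref{l:jets}, where $X$ has degree $e$. This does not change the lower degrees, and adds $dH(z)\,GX(u)$ in degree $e$. The values $dH(z)$ determine $H$, the matrices $G$ span all matrices, and the components of the fields $X$ span the homogeneous polynomials of degree $e$. So a choice of one rational field for each $F_k$ cancels the discrepancy in degree $e$, which is a rational linear function of $H$.
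\end{proof}

\subsection{Noise depending polynomially on a counter}

A deterministic system which uses an operation twice must remember which of the two uses is under way, and the noise can depend on this memory. We now compensate for this dependence when it is polynomial.

An \emph{automaton} has a finite set of \emph{states}, a counter $i$ of its own, and permutations $\pi_i$ of the states. Each state is labelled by a gate, or by a shift $i\mapsto i\pm1$. In one \emph{step}, the automaton performs the label of its state $\gamma$, and then replaces $\gamma$ by $\pi_i(\gamma)$.

A step is a circuit with counter $i$ on the sheets $(\gamma,a)$: we list the layers of all the labels, each acting on the sheets of its own state, and end with $\pi_i$. The automaton is \emph{tame} if this circuit is. Any cyclic sequence of \emph{distinct} pairs $(\gamma,i)$, in which $i$ changes as the labels prescribe, is a periodic orbit for suitable permutations $\pi_i$.

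A \emph{noise of degree $R$} on an automaton assigns to each state a polynomial $H_\gamma(i,u)$ of degree less than $R$. It may depend arbitrarily on the sheet, the side and the counter $j$ of the gates, if there is one. The error is the sum of these polynomials along the orbit. The permutations $\pi_i$ carry no noise.

\begin{proposition}\label{p:share}
Given $d$ and $N$, there is $d_N$, and given also $R$ there is $m_0$, such that the following holds if $m_0$ divides $m$. Consider a tame word in gates of degree at most $d$, and let $K\le\lambda^C$ and $3\le s\le C$. There are $K'\le\lambda^C$ and a tame automaton with a periodic orbit of polynomial length, called its \emph{cycle}, whose effect is that of the word conjugated by a dilation of ratio $\lambda^{-C}$. Moreover:
\begin{enumerate}
\item The cycle is balanced for the counter $i$, and consists of one \emph{stage} for each letter. Labels and stages have degree at most $d_N$. Where a letter runs within $(K,s)$, its stage runs within $(K',s-2)$.
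\item The stage of $g^{\pm1}$ consists of gates $g$ and $g^{-1}$, which alternate, of shifts of $i$, and of gates made of shears. Unless $g$ is a split, each of the latter acts in the same way on all sheets.
\item For each noise $H$ of degree $R$ on the automaton, there is a coherent noise of degree $R$ on the word, linear in $H$, with the following property. Where the word runs within $(K,s)$, the two errors differ by at most $\lambda^{1-N}\|H\|$, modulo a constant depending only on the itinerary. Here $\|H\|$ is the supremum of the $|H_\gamma|$ over the points where the label of $\gamma$ runs within $(K',s-2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We regard merges as letters $g^{-1}$. We can assume that $K$ is a power of $\lambda$ exceeding all scales, and we dilate by $1/(\lambda K)$.

Fix a gate $g$. If it is a split, we use on its two target sheets the coordinates
\[
u=\big(z(x\mp\sigma),\;y/z\big),\qquad z:=\lambda^{s-1}/\sigma .
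\]
In all other cases we keep the given coordinates. So the points under consideration satisfy $|u|\le1/\lambda$ just after $g$ and just before $g^{-1}$. In these coordinates we apply the maps $F_k$ of Lemma~\ref{l:frames}, on all sheets, and we call them \emph{frames}. Their degree is at most some $d'\ge d$, which depends only on $N$ and $d$. We take $R':=Rd'$, and choose $q$ below. Then we let $m_0$ be a multiple of the denominators of the frames. We write $\equiv$ for equality modulo constants and $O(|u|^N)$.

A \emph{petal} is a sequence of distinct states whose total effect is trivial. If a petal $w$ is started with counter value $i$, its error $E_w(i)$ is a polynomial in $i$ of degree less than $R$. Let $w$ be a petal made of two states labelled $g^{-1}$ and $g$. Our first goal is a \emph{tour}: a sequence of states with trivial effect, starting at $i=0$, whose error is $\equiv\pm E_w(0)$, with the sign of our choice. Apart from those of $w$, the states of a tour will be used nowhere else.

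\step{First step: a family of petals with no error}
Introduce two petals $\varsigma_1,\varsigma_2$, each made of a state that increases $i$ and a state that decreases it. Introduce also two copies of the frames, that is, $2p$ pairs of states labelled $F_k$ and $F_k^{-1}$. Each pair is a petal. Let $\Gamma_1$ and $\Gamma_2$ be the sums of their errors over each copy. If we enclose a petal with error $E$ in each of the $p$ pairs of the first copy, we obtain $p$ petals with total error $\equiv\Gamma_1-qE$, provided that $E$ has degree at most $R'$ in $u$.

Consider the list made of $t$ times $\varsigma_1$, $t$ times $\varsigma_2$, and $w$. Let $\Sigma$ be the sum of its errors, and put $q:=p+2t+1$. Form the family consisting of:
\begin{itemize}
\item each member of the list, $2q$ times;
\item each member of the list, enclosed in each of the $2p$ pairs;
\item each pair, enclosed in each pair of the other copy.
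\end{itemize}
For every $i$, its total error is
\begin{equation}\label{e.null}
\equiv2q\Sigma+\big[(2t+1)(\Gamma_1+\Gamma_2)-2q\Sigma\big]+(p-q)(\Gamma_1+\Gamma_2)=0 .
\end{equation}
The same is true if $w$ is replaced by the empty petal. The first item contains $2qt$ \emph{plain} copies of each $\varsigma_e$. The number of all the other petals is $2q+2p(2t+1)+2p^2$. We fix $t$ so large that this is less than $2qt$. Note that $q$ depends on neither $m$ nor $n$.

\step{Second step: placing the petals}
Let $k_0:=4qt$, and cut the nonnegative integers into \emph{blocks} of length $k_0^R$, numbered from $0$. By Prouhet's theorem \cite{Wr}, each block can be partitioned into $k_0$ \emph{classes} over which every polynomial of degree less than $R$ has the same sum. (The class of an element is its digit sum in base $k_0$, modulo $k_0$.)

In each block we assign a plain $\varsigma_1$ to half of the classes, and a plain $\varsigma_2$ to the other half. We assign the other petals of the family to distinct classes, in such a way that a petal containing $\varsigma_e$ never shares a class with a plain $\varsigma_e$. We are free to give the class of the first element of the block either none of these other petals, or the petal $w$.

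The tour goes up from $i=0$ through a number of whole blocks, and comes back. At each $i$ on the way up, it performs the non-plain petal assigned to the class of $i$, if there is one. It moves from $i$ to $i+1$, and later back, by the two states of the plain petal of this class. No state is used twice with the same counter value. By \eqref{e.null} and the equality of the sums over the classes, each block contributes an error $\equiv0$.

Let $i_k:=k\,k_0^R$ be the first element of block $k$. Using our freedom, we can insert or omit one performance of $w$ at $i_k$. Then this block contributes $\pm E_w(i_k)$ instead.

\step{Third step: extrapolation}
Write $\prod_{l<R}(1-X^{2^l})=\sum_{k<2^R}\epsilon_kX^k$. Then $\epsilon_k=\pm1$, $\epsilon_0=1$, and $\sum_k\epsilon_k\varphi(k)=0$ for every polynomial $\varphi$ of degree less than $R$. So for any prime $\varpi>2^R$,
\[
E_w(0)=-\sum_{0<k<2^R}\epsilon_kE_w(i_{k\varpi}).
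\]
Let the tour cover $2^R\varpi$ blocks. We make the appropriate insertion or omission in the blocks $k\varpi$ with $0<k<2^R$, and replace $w$ by the empty petal in all other blocks. The error is $\equiv\pm E_w(0)$, as desired. We use distinct primes, of polynomial size, for distinct tours. Then two tours never use a common state in the same block, and the states of $w$ are never used in block $0$.

\step{Fourth step: the cycle}
For each gate $g$, introduce two permanent states $\gamma$ and $\bar\gamma$, labelled $g$ and $g^{-1}$. The coherent noise will be $H_g:=H_\gamma(0,\cdot)$.

The stage of a letter $g$ starts with a new state $\gamma'$ labelled $g$. It continues with two tours, with errors $\equiv-E_{\bar\gamma\gamma'}(0)$ and $\equiv E_{\bar\gamma\gamma}(0)$. The stage of a letter $g^{-1}$ uses a new state $\bar\gamma'$ labelled $g^{-1}$. It consists of a tour with error $\equiv-E_{\bar\gamma'\gamma}(0)$, followed by $\bar\gamma'$. In both cases, the total is $\equiv$ the coherent error of the letter. All the pairs (state, counter) are distinct, so we have defined the cycle of a tame automaton.

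The frames do not depend on $n$. So if a tour is started anywhere in the polydisk $|u|\le1$, it runs within $(K',s-2)$ for some $K'\le\lambda^C$. Its degree is at most $d'^2$. This gives (a) and (b). On this polydisk, the difference between the error of the tour and $\pm E_w(0)$ is bounded by $\|H\|$ times a polynomial in $n$. Modulo a constant, it vanishes to order $N$ at the origin. The Schwarz lemma gives a further factor $\lambda^{-N}$ for $|u|\le1/\lambda$. Summing over the tours, we obtain (c).
\end{proof}

\section{An attracting fixed point of renormalization}\label{s:fixed}

\begin{otherthm}\label{t:attracting}
For all $d\ge3$ and $N\ge1$, there is an even integer $m$ such that the machine $Q_n$ is $N$-attracting for every large enough $n$.
\end{otherthm}

Proposition~\ref{p:share} assumes that the counter can be read without noise, and no machine can do so. We therefore use two counters, stored in the two coordinates of the plane. A piece that reads one of them is so long in the direction of the other that its noise is essentially polynomial in the other. In this way each counter protects the reading of the other one.

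\begin{proof}
Let $R:=CNd_N^2$, where $C$ is the degree bound of Proposition~\ref{p:rigid}(a). Choose an even $m$ for which Propositions~\ref{p:rigid} and~\ref{p:share} apply.

\step{First step: two automata}
By Lemma~\ref{l:sort}(b), the machine $10Q_n$ is given by a tame circuit $\cC_0$ that runs within $(\lambda^C,6)$ on the complex pieces. We apply Proposition~\ref{p:rigid} and then Proposition~\ref{p:share} to $\cC_0$. We obtain an automaton $\cA_1$, whose counter we call $j$, and bounds $(K_1,4)$.

One step of $\cA_1$ is a tame circuit $\cC_1$ with counter $j$. We apply the same two propositions to $\cC_1$, with the bounds $(K_1,4)$. We obtain an automaton $\cA_2$ with counter $i$, and bounds $(K_2,2)$. One step of $\cA_2$ is a tame circuit $\cC_2$ with two counters.

Up to dilations, a cycle of $\cA_2$ performs a step of $\cA_1$, and a cycle of $\cA_1$ performs $10Q_n$. We have $K_2\le\lambda^C$, and we can assume that $K_2$ exceeds all scales.

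\step{Second step: storing the counters in the plane}
Let $\Delta$ be the least power of $m$ above $\lambda^2K_2$. We encode $(i,j,u)$ as the point
\[
(x,y)=(\Delta i+u_1,\;\Delta j+u_2).
\]
Call a layer of $\cC_2$ \emph{horizontal} if it is a horizontal shear, a shift of $i$, or a permutation depending on $j$. Call all the other layers \emph{vertical}. No layer depends on both counters.

We define a machine $P$. It has one copy of the sheets of $\cC_2$ for each layer. On each copy it performs that layer and passes to the next copy, cyclically. For a vertical layer the pieces are
\[
|x-\Delta i|\le c\Delta,\qquad|y|\le\lambda^2\Delta,
\]
one for each value of $i$. On the sheets involved in a split or merge, we keep only the relevant sides $|x-\Delta i\mp\sigma|\le\sigma/10$. On such a piece the layer is a single polynomial map, \emph{whatever the value of $j$}. For a horizontal layer we exchange the roles of $(x,i)$ and $(y,j)$.

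The machine $P$ is tame, by Lemma~\ref{l:sort}. So $Q_n$ simulates $P$ with cost at most $\lambda^C$, by Proposition~\ref{p:program}. On the other hand,
\begin{equation}\label{e.deep}
\text{a layer running within $(K_2,2)$ does so in a polydisk $(\lambda^{-1}D)_\CC$,}
\end{equation}
where $D$ is a piece of $P$. Hence $P$ simulates $10Q_n$, with cost at most $\lambda^C$ and polynomially bounded times.

A noise on $Q_n$ bounded by $1$ has an error bounded by $\lambda^C$ on the pieces of $P$. We regard this error as a noise on $P$, and replace it on each piece by its Taylor polynomial of degree less than $N$ at the center. By \eqref{e.deep}, this changes the final error by at most $\lambda^{C-N}$. The polynomials are bounded by $\lambda^C$ at the points of \eqref{e.deep}. By linearity, we can treat the horizontal and the vertical layers separately.

\step{Third step: horizontal noise}
A horizontal piece does not depend on $i$, and its polynomial involves $i$ only through $x=\Delta i+u_1$. So the contributions of these pieces during a step of $\cA_2$ define a noise of degree $R$ on $\cA_2$, with $\|H\|\le\lambda^C$. The permutations $\pi_i$ are vertical, and contribute nothing here.

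By Proposition~\ref{p:share}(c), the total error is within $\lambda^{C-N}$ of that of a coherent noise on the words replacing the layers of $\cC_1$. The cycle of $\cA_1$ is balanced. So the latter error is a coboundary, by Proposition~\ref{p:rigid}(b).

\step{Fourth step: vertical noise}
We show that these contributions define a noise of degree $R$ on $\cA_1$. The sequence of states of $\cA_2$ and of values of $i$ is the same in each of its cycles. A vertical piece is determined by these data, the layer, the sheet and the side. Its polynomial involves $j$ only through $y=\Delta j+u_2$.

Consider a step of $\cA_1$ from a state $\gamma$ to a state $\gamma'$. While the layers of the labels are being executed, the itinerary through vertical pieces depends only on $\gamma$, the sheet and the side. So their contribution is a polynomial $H^0_\gamma(j,u)$.

There remains the permutation $\pi_j$, from a sheet $(\gamma,a)$ to $(\gamma',a)$. By Propositions~\ref{p:rigid}(c) and~\ref{p:share}(b), its execution is cut into intervals by alternating uses of $\pi_j$ and $\pi_j^{-1}$. These intervals start alternately on $(\gamma,a)$ and on $(\gamma',a)$. At the start of each interval, the point of the plane is a polynomial function of $u$ which does not depend on $\gamma$, $\gamma'$ or $j$. Within an interval, the itinerary and the plane maps depend only on the starting sheet. So the contribution has the form
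\[
H^1_\gamma(j,u)+H^2_{\gamma'}(j,u),
\]
with no term depending on both states.

We charge $H^0_\gamma$ and $H^1_\gamma$ to the state $\gamma$, and $H^2_{\gamma'}$ to the following step. Over a cycle of $\cA_1$, this moves one term $H^2$ from the end to the beginning, which changes the error by a coboundary. We have obtained a noise on $\cA_1$. Its degree is less than $N\cdot d_N\cdot C\cdot d_N=R$; the last three factors come from a label of $\cA_1$, a word replacing a layer, and a stage of $\cA_2$.

The bounds in both propositions hold letter by letter. So \eqref{e.deep} applies at all the points involved whenever a label of $\cA_1$ runs within $(K_1,4)$, and therefore $\|H\|\le\lambda^C$. By Propositions~\ref{p:share}(c) and~\ref{p:rigid}(b), now applied to $\cC_0$, the error is within $\lambda^{C-N}$ of a coboundary.

\step{Conclusion}
Each complex piece of $10Q_n$ has a single itinerary, so the constants that we neglected are constant on it. The gauges depend linearly on finitely many Taylor coefficients. Thus, for large $N$, Lemma~\ref{l:criterion} applies to the composed simulation of $10Q_n$ by $Q_n$. It gives perturbations of size $O(\lambda^{(C-N)k})$ with distortion $O(\lambda^{Ck})$. Since $C$ does not depend on $N$, it suffices to run the construction with $C(N+1)$ in place of $N$.
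\end{proof}

\section{Robustness of high emergence}\label{s:emergence}

\subsection{Universal maps form an open set}

\begin{proof}[Proof of the first assertion of Theorem~\ref{t:univ}]
Take $d=3$, and choose $m$ and $n_0$ so that $Q:=Q_{n_0}$ is $1$-attracting and Proposition~\ref{p:approx} applies. Fix corresponding constants $r_0$ and $\delta$. Using translations and one common dilation, we place the pieces of $Q$ and their images inside the open unit disk, keeping different sheets apart. Then $Q$ becomes an area- and orientation-preserving embedding of finitely many disjoint rectangles. By isotopy extension and Moser's trick, it extends to an area-preserving diffeomorphism of the plane.

Let $\cU$ be the set of maps $f$ with the following property: for some $t\ge1$ and some embedding $\Psi$ with constant Jacobian of an open subset of the plane, $\Psi^{-1}\circ f^t\circ\Psi$ is defined on the pieces and is a perturbation of $Q$ of $C^{r_0}$ size less than $\delta$. This set is $C^{r_0}$-open, and it contains every universal map.

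Every $f\in\cU$ approximates $Q$, and therefore all the machines of Proposition~\ref{p:approx}. In particular, it approximates any product of polynomial shears, restricted to an arbitrarily large square. By Turaev's theorem \cite{Tu}, compositions of polynomial H\'enon-like maps $(y,-x+V(y))$ are $C^\infty$-dense among the area- and orientation-preserving embeddings of the disk. These maps are products of shears, so $f$ is universal.
\end{proof}

The proof shows also that a universal map approximates the machines $Q_n$, for all parameters $d$ and $m$ and all large $n$.

\subsection{A machine with many islands}

We use Moser's small twist theorem \cite[Theorem~3]{Mos}. It provides an integer $r_1$ with the following property. Let $\omega$ be a smooth function without critical points, and let $0<h\le1$. Consider a map of an annulus of the form
\[
(\theta,\rho)\mapsto(\theta+h\,\omega(\rho),\rho)+h\,v(\theta,\rho),
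\]
such that every essential closed curve meets its image. If $v$ is $C^{r_1}$-small, independently of $h$, then the map has an invariant essential closed curve.

\begin{lemma}\label{l:KAM}
Let $d\ge3$ be odd, and let $G_h(u):=J(u_1-hu_2^d,u_2)$. There is $h>0$ such that every area-preserving embedding of $[-2,2]^2$ which is $C^{r_1}$-close to $G_h^4$ has a compact invariant set containing $[-\frac12,\frac12]^2$.
\end{lemma}

\begin{proof}
Up to $O(h^2)$ in every $C^r$ norm, $G_h^4$ is the time-$h$ map of a nonzero multiple of the Hamiltonian $u_1^{d+1}+u_2^{d+1}$. This Hamiltonian is homogeneous of degree greater than $2$, so its frequency has no critical points. In action-angle coordinates, Moser's theorem applies on the annulus $1\le u_1^{d+1}+u_2^{d+1}\le2$, for small $h$ and perturbations of size $h^2$. The intersection property follows from the preservation of area. We take the disk bounded by an invariant curve.
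\end{proof}

Fix an integer $A\ge\max(10^4,20/c)$. Let $B$ be the least power of $2$ such that $cB\ge2(4A+1)$. Then $B\le20A/c\le A^2$. Let $d\ge3$ be odd and such that $B^{4/(d-1)}\le2$. With the notation \eqref{e.stack}, we define a machine $W$ on three sheets. Here $1\le|b|\le A$, and $b^*:=b+3A$ is a marked copy of the letter $b$.
\[
\begin{array}{c|c|c|c}
\text{sheet}&\text{piece}&\text{map}&\text{target sheet}\\\hline
0&I\times I_b&(p_{b^*}(x),\,p_b^{-1}(y))&1\\
1&I\times I_b&(p_b(x),\,p_b^{-1}(y))&1\\
1&I\times I_0&(x-y^d,\,y)&2\\
2&I_b\times I&(p_b^{-1}(x),\,p_b(y))&2\\
2&I_{b^*}\times I&J(p_{b^*}^{-1}(x),\,p_b(y))&0
\end{array}
\]
By Lemma~\ref{l:sort}, this machine is tame for this $d$ and every even $m$.

From now on $L$ is an arbitrary large integer. Let $w,w'\in\{1,\dots,A\}^L$, and start at the point $(p_{w'}(u_1),p_w(u_2))$ of sheet $0$, with $u$ small. The machine moves $w$ to the first stack, shears, brings $w$ back, and rotates. After $2L+1$ steps, the pair $(w',w)$ has become $(-w,w')$, and $u$ has become $G_{B^{2L}}(u)$. After four such rounds the words are back in place.

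Define $\eta$ by $B^{2L}\eta^{d-1}=h$, with $h$ from Lemma~\ref{l:KAM}. In the coordinates $u/\eta$, the return map $W^{8L+4}$ is exactly $G_h^4$. The orbit of the square $|u/\eta|\le2$ stays in the halves of the pieces. Perturbations grow at most exponentially along $8L+4$ iterates, and the changes of coordinates have norm $B^{O(L)}$. So there is a constant $C_W$, depending only on $W$, for which Lemma~\ref{l:KAM} gives the following.

\begin{lemma}\label{l:islands}
Let $L$ be large, and let $\tilde W$ be a perturbation of $W$ of $C^{r_1}$ size at most $B^{-C_WL}$. Then sheet $0$ contains disjoint compact sets $O_{w,w'}$, invariant under $\tilde W^{8L+4}$, of area at least $\eta^2B^{-2L}\ge\mathrm{const}\cdot2^{-L}B^{-2L}$. Their orbits stay in the pieces. For every nonempty factor $\beta$ of $w_2\dots w_L$, each orbit of $O_{w,w'}$ visits the strip $I\times p_\beta(I)$ of sheet $1$ at least once per period. \qed
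\end{lemma}

\subsection{Counting the statistics}

\begin{proof}[Proof of the second assertion of Theorem~\ref{t:univ}]
Let $f$ be universal, and fix $A$ and $W$ as above. Choose $N$ with $2^{N/2}>B^{C_W}$. By Theorem~\ref{t:attracting} and Proposition~\ref{p:program}, there is an $N$-attracting machine $Q_n$ that simulates $W$. Since $f$ approximates $Q_n$, it realizes perturbations of $W$ of $C^{r_1}$ size $O(\Lambda^{-Nk})$ with distortion $O(\Lambda^k)$, for some $\Lambda>1$. Take the largest $k$ such that $\Lambda^k\le2^{L/2}$. We see that for \emph{every} large $L$, the map $f$ realizes a perturbation to which Lemma~\ref{l:islands} applies, through a map $\Psi$ with distortion at most $2^L$.

For $w\in\{1,\dots,A\}^L$, let $\Omega_w:=\bigcup_{w'}\Psi(O_{w,w'})$. These sets are disjoint. Since $B/A\le20/c$, there is an absolute constant $C_1$ such that, for large $L$,
\[
\Leb(\Omega_w)\ge\mathrm{const}\cdot4^{-L}A^L2^{-L}B^{-2L}\ge A^{-L}C_1^{-L}.
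\]

Let $\ell$ be the least integer such that $A^\ell\ge10^L$. Then $\ell\le L/2$ and $B^\ell\le A^2100^L$. For $\beta\in\{1,\dots,A\}^\ell$, let $V_\beta$ be the image under $\Psi$ of the strip $I\times p_\beta(I)$ of sheet $1$. The mutual distances of these compact sets are at least $2^{-L}B^{-\ell}>2\cdot300^{-L}$. A period of an island lasts at most $(8L+4)2^L\le3^L$ iterates of $f$. Therefore
\[
\mathbf e^f(x)(V_\beta)\ge3^{-L}
\]
for almost every $x\in\Omega_w$ and every factor $\beta$ of $w_2\dots w_L$ of length $\ell$.

Say that a probability measure $\mu$ \emph{serves} $w$ if $\mathsf W_1(\mathbf e^f(x),\mu)<\frac12\,900^{-L}$ for some such $x$. In this case, for each of these factors $\beta$, the measure $\mu$ gives mass at least $\frac12\,3^{-L}$ to the $300^{-L}$-neighborhood of $V_\beta$. These neighborhoods are disjoint. So for a given $\mu$ at most $2\cdot3^L\le A^{\ell/2}$ words $\beta$ have this property. Cutting $w_2\dots w_L$ into consecutive factors of length $\ell$, we see that the proportion of words $w$ served by $\mu$ is at most
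\[
\big(A^{-\ell/2}\big)^{\lfloor(L-1)/\ell\rfloor}\le A^{-L/4}.
\]

Now take fewer than $\frac12A^{L/4}$ measures $\mu_i$. At least half of the words $w$ are served by none of them. Hence
\[
\int_M\min_i\mathsf W_1(\mathbf e^f(x),\mu_i)\,d\Leb(x)\ge\tfrac14(900\,C_1)^{-L}>C_2^{-L},
\]
where $C_2:=1000\,C_1$ is an absolute constant. So $\Eme_\Leb(f)(C_2^{-L})\ge\frac12A^{L/4}$ for all large $L$. Since the emergence is monotone in $\epsilon$,
\[
\liminf_{\epsilon\to0}\frac{\log\Eme_\Leb(f)(\epsilon)}{-\log\epsilon}\ge\frac{\log A}{4\log C_2}.
\]
The integer $A$ is arbitrarily large, so \eqref{e.main} holds.
\end{proof}

\end{document}
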